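# Hydrodynamic Long-Time Tails from Non-Gradient Exclusion Processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study exclusion processes on $\mathbb Z^d$, $d\le3$, with arbitrary positive finite-range exchange rates that are reversible for the Bernoulli measures. The process starts from a periodic configuration, or from any periodic and exponentially mixing law. We prove that local observables approach equilibrium like $t^{-d/2}$, with the amplitude predicted by fluctuating hydrodynamics and a power-saving error. This establishes the long-time tail after a quench predicted in [LMMR] for models with no duality, gradient structure, monotonicity or small parameter. The proof combines local entropy production for conditioned processes with a decay estimate for the equilibrium semigroup.

## 1. Introduction

A system with a conserved density relaxes slowly even if it starts with no density gradient, because equilibrium fluctuations have to be built by transporting mass. Fluctuating hydrodynamics describes this by the equation
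$$\partial_tY=\nabla\cdot D\nabla Y+\nabla\cdot(\sqrt{2\chi D}\,\xi).$$
Here $D$ is the diffusion matrix, $\chi$ is the equilibrium variance per site and $\xi$ is white noise. If the initial variance per site is $\chi_0$, then the mode $k$ has variance $\chi+(\chi_0-\chi)e^{-2tk\cdot Dk}$. Integrating over $k$ gives an excess variance of order $t^{-d/2}$. Lux, Müller, Mitra and Rosch [LMMR] predicted that generic local observables of a diffusive system inherit this tail after a quench.

For symmetric simple exclusion the prediction can be checked by duality. Without duality there are two obstacles.

- The tail is quadratic in the fluctuation field. Even an optimal bound $t^{-d/2}$ on the relative entropy per site controls observables only to order $t^{-d/4}$.
- The initial law is singular with respect to equilibrium, so the early evolution is not perturbative. The currents produced during this period could feed long wavelengths and change $\chi_0$.

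We overcome both in dimensions one, two and three.

### 1.1. The Model

Let $\eta\in\{0,1\}^{\mathbb Z^d}$ and let $\tau_x$ denote translation. For $i=1,\dots,d$, fix a strictly positive local function $c_i$ that does not depend on $\eta_0$ or $\eta_{e_i}$. For a bond $b=\{x,x+e_i\}$, set $c_b=\tau_xc_i$ and let $\eta^b$ be $\eta$ with the two spins on $b$ exchanged. The process $\eta(t)$ has generator
$$\mathscr Lg=\sum_bc_b\nabla_bg,\qquad \nabla_bg(\eta)=g(\eta^b)-g(\eta),$$
and semigroup $P_t$. Every Bernoulli measure $\nu_\rho$ is reversible. For local $g$ we write $\hat g(\rho)=\mathbf E^{\nu_\rho}g$.

Set $\chi=\rho(1-\rho)$, and let $J_i=c_i(\eta_0-\eta_{e_i})$ be the current. The diffusion matrix is
$$D_{ik}=\hat c_i(\rho)\,\delta_{ik}-\chi^{-1}\int_0^\infty\sum_x\mathrm{Cov}_{\nu_\rho}(P_uJ_i,\tau_xJ_k)\,du.\tag{1.1}$$
It is positive definite and agrees with the usual variational formula [Sp, Section II.2.2].

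### 1.2. Main Theorem

**Assumption 1.1.** The initial law $\mu$ is invariant under translations by $(\mathfrak m\mathbb Z)^d$ for some integer $\mathfrak m\geq1$. For all disjoint finite sets $A,B$, its marginals satisfy
$$\|\mu_{A\cup B}-\mu_A\otimes\mu_B\|_{\rm TV}\le C|A||B|e^{-\mathrm{dist}(A,B)/C}.$$
Write $\widetilde\sum_x$ for the average over a period cell. We assume that $\rho=\widetilde\sum_x\mathbf E^\mu\eta_x$ lies in $(0,1)$, and we set $\chi_0=\widetilde\sum_x\sum_y\mathrm{Cov}_\mu(\eta_x,\eta_y)$.

**Theorem 1.2.** *Let $d\le3$ and suppose that Assumption 1.1 holds. There is $\kappa>0$ such that for every local function $f$, as $t\to\infty$,*
$$\widetilde{\sum_x}\,\mathbf E\,\tau_xf(\eta(t))=\hat f(\rho)+\frac{(\chi_0-\chi)\,\hat f''(\rho)}{2\,(8\pi t)^{d/2}\sqrt{\det D}}+O(t^{-d/2-\kappa}).$$

- Periodic configurations, such as the checkerboard, are allowed and have $\chi_0=0$. High-temperature Gibbs measures with finite-range interaction are also allowed.
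- To leading order the process remembers only the two numbers $\rho$ and $\chi_0$. The rate $t^{-d/2}$ is exact whenever $(\chi_0-\chi)\hat f''(\rho)\neq0$.
- We expect the formula in every dimension, but we do not prove it for $d\ge4$. The restriction comes from the power-counting in Lemmas 5.3 and 6.2.

### 1.3. Background

Near equilibrium, the decay $\mathrm{Var}_{\nu_\rho}(P_tf)\sim Ct^{-d/2}$ was proved for zero-range processes in [JLQY] and for the present models in [GY]. That asymptotic is governed by $\hat f'(\rho)$ and concerns square-integrable perturbations of equilibrium. For symmetric simple exclusion from stationary initial laws, rates in Ornstein's distance were obtained in [BCP] by coupling.

Non-equilibrium central limit theorems were proved in [CY] for one-dimensional Ginzburg–Landau models, and in [JM, LS] for weakly asymmetric and gradient exclusion in $d\le3$. These works concern the density field near a local equilibrium. To our knowledge, the tail in Theorem 1.2 has not been derived before for a lattice gas whose correlation functions do not satisfy closed equations.

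We use several existing techniques.

- The entropy method is from [GPV]. Its diffusive localization is due to Fritz [Fr], and the $L^2$ analogue is the cutoff estimate of [JLQY].
- Yang [Y] combined local entropy production with stationary estimates for a periodic copy of the dynamics on a mesoscopic block. We use this device in Sections 5 and 6.
- Section 4 follows the compactness scheme of Avellaneda and Lin [AL]. Other approaches to quantitative homogenization of particle systems are in [GGM, FGW].
- The time-dependent choice of scale in Lemma 5.2 is in the spirit of Schonbek's Fourier splitting [Sc].

### 1.4. Organization

- Section 2 sets up the framework and describes the strategy.
- Section 3 gives local equilibrium estimates.
- Section 4 proves the equilibrium decay estimate and decomposes the current.
- Section 5 bounds the local entropy.
- Section 6 proves Theorem 1.2.

### 1.5. Comments on Notation

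- We write $\nu=\nu_\rho$, $\bar\eta_x=\eta_x-\rho$, $\bar\eta_A=\prod_{x\in A}\bar\eta_x$ and $\mathscr A=\nabla\cdot D\nabla$. The norm $\|\cdot\|_p$ is that of $L^p(\nu)$.
- Constants in $\lesssim$ may depend on the rates, on $\mu$ and on fixed exponents. The exponent $M$ is arbitrarily large.
- We set $\Lambda_r=[-r,r]^d\cap\mathbb Z^d$. For $\Lambda\subset\mathbb Z^d$, the spins in $\Lambda$ generate the $\sigma$-algebra $\mathscr F_\Lambda$, and $N_\Lambda$ is their sum.
- $P^R_t$ and $\mathscr L^R$ refer to the periodic dynamics on $\Lambda_R$, with all other spins frozen. Block sizes always exceed a large constant.
- A *test function at scale $L$* is a smooth $\psi$ with $|\partial^j\psi(x)|\le C_{j,M}L^{-d-|j|}(1+|x-x_0|/L)^{-M}$ for some $x_0$ and all $j,M$. We set $\nabla_i\psi=\psi(\cdot+e_i)-\psi$.
- We write $g[\psi]=\sum_x\psi(x)\tau_xg$ and $Y(\psi)=\sum_x\psi(x)\bar\eta_x$. The value of $Y(\psi)$ at time $t$ is $Y_t(\psi)$.
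- Fix a nonzero smooth $\varphi\ge0$ supported in $[-\frac14,\frac14]^d$. Set $\varphi_r(x)=\varphi(x/r)/\sum_y\varphi(y/r)$ and $u_r(x)=Y(\varphi_r(\cdot-x))$.

## 2. Framework

### 2.1. Quantities of Interest

Every local function has an expansion $g=\sum_Ag_A\bar\eta_A$. We call $|A|$ the *degree* of the corresponding term.

**Definition 2.1.** A local function $g$ is *balanced* if $\hat g$ vanishes on $[0,1]$. Equivalently, $\sum_{|A|=n}g_A=0$ for all $n$. Equivalently, $\mathbf E^\nu[g\mid N_\Lambda]=0$ for every finite $\Lambda$ containing the support of $g$.

The currents $J_i$ are balanced, and $P^R_t$ preserves balance. We also define
$$\|g\|_{\rm ex}^2=\sum_x\mathrm{Cov}_\nu(g,\tau_xg)=\lim_{r\to\infty}|\Lambda_r|^{-1}\mathrm{Var}_\nu\sum_{x\in\Lambda_r}\tau_xg.$$
This seminorm vanishes on $\tau_xg-g$ and is contracted by $P_t$. If $g$ is supported in $\Lambda_r$, then $\|g\|_{\rm ex}\lesssim r^{d/2}\|g\|_2$.

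**Definition 2.2.** Let $T$ be a large parameter and let $\mathbf P$ be the law of the process. A law $\mathbf Q=\mathbf P(\cdot\mid\mathscr E)$ is *admissible* if $\mathscr E$ is a path event with $\mathbf P(\mathscr E)\ge T^{-M}$. Its marginal at time $s$ is $\mathbf Q_s$.

- We write $a\lessapprox b$ if $a\le C_{\varepsilon,M}T^\varepsilon b$ for all $\varepsilon,M>0$, uniformly over admissible laws.
- We write $X\prec b$ if $\mathbf P(|X|>T^\varepsilon b)\le C_{\varepsilon,M}T^{-M}$ for all $\varepsilon,M>0$.

Conditioning on $\{\pm X>T^\varepsilon b\}$ shows that
$$|\mathbf E^{\mathbf Q}X|\lessapprox b\ \text{ for all admissible }\mathbf Q\quad\Longrightarrow\quad X\prec b.\tag{2.1}$$
Conversely, if $X\prec b$ and both $|X|$ and $1/b$ are at most $T^C$, then $\mathbf E^{\mathbf Q}X^2\lessapprox b^2$.

By Girsanov's theorem, exchanges have predictable rates $\tilde c_b$ under $\mathbf Q$. Define
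$$j_b(s)=\mathbf E^{\mathbf Q}\big[\tilde c_b\log(\tilde c_b/c_b)-\tilde c_b+c_b\big],\qquad j=\sum_bj_b.$$
Then $\int j\,ds\le H(\mathbf Q|\mathbf P)\le M\log T$. For predictable $y$, Cauchy–Schwarz gives
$$|\mathbf E^{\mathbf Q}(\tilde c_b-c_b)y|\lesssim(j_b\,\mathbf E^{\mathbf Q}y^2)^{1/2}+\|y\|_\infty j_b.\tag{2.2}$$
Let $\mathfrak M$ be the $\mathbf P$-compensated sum of jumps $y_b(s)$ made at the exchange times. By (2.2),
$$|\mathbf E^{\mathbf Q}\mathfrak M|\lessapprox\Big(\int\sum_b\mathbf E^{\mathbf Q}y_b^2\,ds\Big)^{1/2}+\sup|y_b|.\tag{2.3}$$

**Definition 2.3.** If a law $q$ has density $f_\Lambda$ with respect to $\nu$ on $\mathscr F_\Lambda$, set
$$\mathfrak H_\Lambda(q)=\mathbf E^\nu f_\Lambda\log f_\Lambda,\qquad\mathfrak D_\Lambda(q)=\sum_{b\subset\Lambda}\|\nabla_b\sqrt{f_\Lambda}\|_2^2.$$
For $0<\alpha\le d/2$, *property* $\mathbf H(\alpha)$ is the bound
$$\mathfrak H_{x+\Lambda_W}(\mathbf Q_s)\lessapprox W^ds^{-\alpha}\qquad\text{for all }x\in\mathbb Z^d,\quad1\le s\le T,\quad W\ge\sqrt s.$$

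### 2.2. Cited Results

- **(C1)** [Ya] On a cube of side $r$, the uniform measure with any fixed number of particles satisfies $\mathrm{Ent}(g^2)\le Cr^2\sum_b\mathbf E(\nabla_bg)^2$. Hence it satisfies the Poincaré inequality with constant $Cr^2$.
- **(C2)** [Fu] Consider the process on $(\mathbb Z/N\mathbb Z)^d$ started from $\nu$. For smooth periodic $G$, the fields $N^{-d/2}\sum_xG(x/N)\bar\eta_x(N^2t)$ converge in finite-dimensional distributions. The limit is centred Gaussian with covariance $\chi\int G\,e^{|t-s|\mathscr A}G'$.
- **(C3)** [Li, Section VIII.1] The generator $\mathscr L_0=\sum_b\nabla_b$ acts on the coefficients $g_A$ as the exclusion process $A_s$ of finite sets. If $X$ is the one-particle walk, then $\mathbf P_A(A_s\subset S)\le\prod_{x\in A}\mathbf P_x(X_s\in S)$.
- **(C4)** [St, Section III.2] For $p\ge2$, a symmetric Markov semigroup extends to a holomorphic family of $L^p$ contractions on $|\arg z|<\pi/p$. By Cauchy's formula, its $k$-th derivative at time $\sigma$ has norm at most $C_k(p/\sigma)^k$.

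### 2.3. Strategy

Modulo translations, the equilibrium semigroup damps balanced functions faster than any quadratic function of the density that is not balanced. We use this fact twice.

First we apply it to the current. This shows that early currents do not affect long wavelengths, and it linearizes the later evolution. These two facts improve $\mathbf H(\alpha)$ from a small exponent up to $\mathbf H(d/2)$.

Second, we apply it to the difference between $\bar\eta_A$ and a smeared monomial of the same degree. The smeared quadratic monomial is computed from the linearized equation and produces the tail.

## 3. Local Equilibrium Estimates

Let $S_b$ be the union of $b$ and the support of $c_b$. Fix an integer $\mathfrak r$ that bounds the diameters of the sets $S_b$. Put
$$\Lambda^k=\Lambda_{\mathfrak rk},\qquad\omega_k=W^{-1}e^{-k/W},\qquad\zeta(x)=e^{-|x|_\infty/(\mathfrak rW)}.$$
For admissible $\mathbf Q$, define
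$$\mathfrak e=W^{-d}\sum_{k\ge0}\omega_k\mathfrak H_{\Lambda^k}(\mathbf Q_s),\qquad\mathfrak d=W^{-d}\sum_{k\ge0}\omega_k\mathfrak D_{\Lambda^k}(\mathbf Q_s),\qquad V_r=W^{-d}\sum_x\zeta(x)\mathbf E^{\mathbf Q_s}u_r(x)^2.$$
We always have $W^{-d}\mathfrak H_{\Lambda_W}(\mathbf Q_s)\lesssim\mathfrak e\lesssim1$. The origin may be replaced by any other centre.

**Lemma 3.1.** *For integers $r$ with $C\le r\le W/C$, the following hold in the sense of distributions in $s$:*
$$\mathfrak e'\le-c\,\mathfrak d+CW^{-2}\mathfrak e+CW^{-d}j,\tag{3.1}$$
$$\mathfrak e'\le-cr^{-2}\mathfrak e+Cr^{-2}(V_r+r^{-d}\log r)+CW^{-d}j.\tag{3.2}$$

**Lemma 3.2.** *Let $F$ be supported in $\Lambda_r$. Let $R\ge2r$, $\sigma\ge1$ and $u\le\sigma$. Uniformly in the density,*
$$\|(P_u-P_u^R)F\|_2+R^{-d}\|(\mathscr L-\mathscr L^R)P^R_uF\|_2\lesssim e^{-cR/\sqrt\sigma}\|F\|_2.$$

Telescoping over the blocks $\Lambda_{2^kR}$ gives
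$$\|(P_u-P_u^R)F\|_{\rm ex}\lesssim\sum_{k\ge0}(2^kR)^{d/2}e^{-c2^kR/\sqrt\sigma}\|F\|_2.\tag{3.3}$$

**Lemma 3.3.** *Let $g$ be supported in $\Lambda=\Lambda_R$, and write $\mathfrak H=\mathfrak H_\Lambda(q)$ and $\mathfrak D=\mathfrak D_\Lambda(q)$. Then*
$$|\mathbf E^qg-\mathbf E^\nu g|\lesssim\|g\|_2\mathfrak H^{1/2}+\|g\|_\infty\mathfrak H,\qquad\mathbf E^qg^2\lesssim\|g\|_2^2+\|g\|_\infty^2\mathfrak H.\tag{3.4}$$
*If $g$ is balanced, set $\Sigma^2=\mathbf E^q\mathbf E^\nu[g^2\mid N_\Lambda]$. Then*
$$|\mathbf E^qg|\lesssim R\,\mathfrak D^{1/2}\Sigma+\|g\|_\infty R^2\mathfrak D,\qquad\Sigma\lesssim\|g\|_2+\|g\|_\infty\mathfrak H^{1/2}.\tag{3.5}$$

**Lemma 3.4.** *Let $1\le s\le T$. Consider at most $T^C$ variables $X_z$, $z\in\mathbb Z^d$, where $X_z$ depends on the trajectory up to time $2s$ within distance $Cs$ of $sz$. If $\mathbf EX_z^2\le T^C$ and $X_z\prec b_z$ with $b_z\ge T^{-C}$, then*
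$$\sum_z(X_z-\mathbf EX_z)\prec\Big(\sum_zb_z^2\Big)^{1/2}.$$
*Moreover, a test function $\psi$ at scale $L\le T$ satisfies $|\mathbf EY_u(\psi)|\lesssim L^{-M}$ for all $u$, and $Y_0(\psi)\prec L^{-d/2}$.*

### 3.1. Proof of (3.1) and Lemma 3.2

Call $b$ *interior* for $k$ if $S_b\subset\Lambda^k$. Let $\partial_k$ be the set of other bonds that meet $\Lambda^k$. The sets $\partial_k$ are disjoint, and bonds in $\partial_k$ are interior for $k+1$. We treat two cases together.

- **(a)** $N_k=\mathfrak H_{\Lambda^k}(\mathbf Q_s)$, and $g_k,g_{k,b}$ are the square roots of the densities of $\mathbf Q_s$ on $\Lambda^k$ and $\Lambda^k\cup S_b$. We may assume these are positive. Indeed, we can run the stationary process instead of $\mathbf Q$ with a small probability, which does not increase $j$, and then let that probability tend to zero.
- **(b)** $g=(P_s-P^R_s)G$ for some $G\in L^2(\nu)$. Here $g_k,g_{k,b}$ are its conditional expectations on the same two sets, $N_k=\|g_k\|_2^2$ and $j=0$. We restrict to $k<\lfloor R/\mathfrak r\rfloor-2$.

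Set $E_k=\frac12\sum_{b\text{ interior}}\mathbf E^\nu c_b(\nabla_bg_k)^2$, and write $\Delta X_k=X_{k+1}-X_k$. Then
$$\sum_{b\in\partial_k}\|\nabla_bg_{k,b}\|_2^2\lesssim\Delta E_k,\qquad\sum_{b\in\partial_k}\|g_{k,b}-g_k\|_2^2\lesssim\Delta N_k.\tag{3.6}$$
The first bound is convexity of the Dirichlet form. For the second, split $\partial_k$ into boundedly many classes with disjoint sets $S_b$. In case (b) use orthogonality. In case (a), $\|g_{k,b}-g_k\|_2^2$ is at most the conditional relative entropy of $S_b$ given $\Lambda^k$. These entropies are superadditive because $\nu$ is a product measure.

We claim that
$$N_k'\le-2E_k+C\sum_{b\in\partial_k}\Big(\|\nabla_bg_k\|_2\|\nabla_bg_{k,b}\|_2+W^{-1}\|\nabla_bg_k\|_2^2\Big)+2j+W\sum_{b\in\partial_k}j_b.\tag{3.7}$$
In case (b) this follows from $N_k'=-\sum_b\mathbf E^\nu c_b\nabla_bg\,\nabla_bg_k$.

In case (a) we have $N_k'=\sum_b\mathbf E^{\mathbf Q}\tilde c_by_b$ with $y_b=2\nabla_b\log g_k$. For any $K>0$, Young's inequality bounds the $b$-th term by
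$$Kj_b+\mathbf E^{\mathbf Q}c_bK(e^{y_b/K}-1).$$
For interior bonds take $K=2$. The resulting expectations sum to $-2E_k$.

For $b\in\partial_k$ take $K=W$, and put $\Theta(y)=W(e^{y/W}-1)$. Pair $\eta$ with $\eta^b$. Let $a\le a'$ be the two values of $g_k$, let $\phi,\phi'$ be the corresponding values of $g_{k,b}$, and set $y=2\log(a'/a)$. Since $S_b$ has bounded size, $\phi\le Ca$. Also $ay\le a\Theta(y)\le2(a'-a)$. Therefore
$$\phi^2\Theta(y)+\phi'^2\Theta(-y)\le2\phi\,\Theta(y)\big(\phi-\phi'e^{-y/2W}\big)_+\lesssim(a'-a)\Big(|\phi-\phi'|+\frac{a'-a}W\Big).$$
This proves (3.7).

We have $\|\nabla_bg_k\|_2\le\|\nabla_bg_{k,b}\|_2+2\|g_{k,b}-g_k\|_2$. By (3.6), for large $W$ the second term on the right of (3.7) is at most $\frac W2\Delta E_k+CW^{-1}\Delta N_k$. Write $X^\omega=\sum_{k_0\le k<k_1}\omega_{k-k_0}X_k$. Summation by parts gives
$$(N^\omega)'\le-E^\omega+CW^{-2}N^\omega+Cj+Ce^{-(k_1-k_0)/W}(E_{k_1}+W^{-2}N_{k_1}).$$
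In case (a), take $k_0=0$ and let $k_1\to\infty$. Since $\mathfrak D_{\Lambda^{k-1}}\lesssim E_k$, we obtain (3.1).

In case (b), suppose only that $R\ge3r/2$. We may assume $R\ge C\sqrt\sigma$. Take $W$ of order $\sqrt\sigma$, $k_0=\lceil r/\mathfrak r\rceil$ and $k_1=\lfloor R/\mathfrak r\rfloor-2$. We have $N^\omega(0)=0$. The energy inequalities for the two semigroups give $\int E_{k_1}ds+\sup_sN_{k_1}\lesssim\|G\|_2^2$. By Gronwall's inequality,
$$\big\|\mathbf E^\nu[(P_u-P_u^R)G\mid\mathscr F_{\Lambda_r}]\big\|_2\lesssim e^{-cR/\sqrt\sigma}\|G\|_2.$$
The adjoint of this bound is the first estimate of Lemma 3.2. No constant in case (b) depends on the density.

Finally, on functions of $\Lambda_R$, the operator $\mathscr L-\mathscr L^R$ is a sum of $O(R^{d-1})$ exchanges near the boundary. Each of them annihilates $P_u^{\lceil3R/4\rceil}F$, which is exponentially close to $P_u^RF$ by the first estimate. ∎

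### 3.2. Proofs of Technical Estimates

*Proof of (3.2).* Let $\Lambda$ be a disjoint union of cubes $B$ of side $r$, and let $q=\mathbf Q_s$. Let $\bar q$ have density $\mathbf E^\nu[f_\Lambda\mid(N_B)_B]$. Then $\mathfrak H_\Lambda(q)=H(q|\bar q)+H(\bar q|\nu)$.

By (C1) and tensorization, $H(q|\bar q)\lesssim r^2\mathfrak D_\Lambda(q)$. With $\rho_B=N_B/|B|$, the elementary lower bound on binomial probabilities gives
$$H(\bar q|\nu)\lesssim\sum_B\big(\log r+r^d\,\mathbf E^q(\rho_B-\rho)^2\big).$$
Let $X_B$ be the average of $r^d(u_r(x)-\rho_B+\rho)^2$ over those $x\in B$ for which $u_r(x)$ is supported in $B$. A positive fraction of the sites qualify. The canonical measure on $B$ is at most $(|B|+1)\nu_{\rho_B}$. Hence Hoeffding's and Jensen's inequalities give $\mathbf E^\nu[e^{cX_B}\mid N_B]\lesssim r^d$. The entropy inequality yields
$$\sum_B\mathbf E^qX_B\lesssim H(q|\bar q)+\sum_B\log r.$$
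Altogether,
$$\mathfrak H_\Lambda(q)\lesssim r^2\mathfrak D_\Lambda(q)+\sum_{x\in\Lambda}\big(\mathbf E^qu_r(x)^2+r^{-d}\log r\big).$$
Cover each $\Lambda^k$ by such a set within distance $r$, and sum against $\omega_k$. Since $r\le W$, we get $\mathfrak e\lesssim r^2\mathfrak d+V_r+r^{-d}\log r$. Inserting this in (3.1) gives (3.2). ∎

*Proof of Lemma 3.3.* Let $\phi=\sqrt{f_\Lambda}$. Expanding $\phi$ around $1$ and using $\|\phi-1\|_2^2\le\mathfrak H$ gives (3.4). If $g$ is balanced and $\bar\phi=\mathbf E^\nu[\phi\mid N_\Lambda]$, then
$$\mathbf E^qg=2\mathbf E^\nu\bar\phi(\phi-\bar\phi)g+\mathbf E^\nu(\phi-\bar\phi)^2g.$$
Now use Cauchy–Schwarz, the bound $\bar\phi^2\le\mathbf E^\nu[f_\Lambda\mid N_\Lambda]$, and the Poincaré inequality in (C1). The bound on $\Sigma$ follows from (3.4). ∎

*Proof of Lemma 3.4.* Use the graphical construction. Outside an event of probability $O(T^{-M})$, each $X_z$ is determined by the initial spins and clocks within distance $sT^\varepsilon$ of $sz$. Split the indices into $O(T^{d\varepsilon})$ classes in which these regions are $sT^\varepsilon$ apart. By Assumption 1.1, each class is within total variation $O(T^{-M})$ of an independent family. Truncate at $T^\varepsilon b_z$ and apply Hoeffding's inequality.

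The function $x\mapsto\mathbf E\bar\eta_x(u)$ is periodic and has zero average, by conservation of mass. Repeated summation by parts gives $|\mathbf EY_u(\psi)|\lesssim L^{-M}$. The bound on $Y_0(\psi)$ follows from the first assertion with $s=1$. ∎

## 4. Invariant Measure Estimates

**Proposition 4.1.** *For every $0<a<d/2+2$ and every balanced $F$ supported in $\Lambda_r$,*
$$\|P_\sigma F\|_{\rm ex}\le C_a\,(r/\sqrt\sigma)^a\,r^{d/2}\|F\|_2.$$

There are two ingredients. The first chooses a good representative of a function modulo translations. The second gives the decay over one large, fixed ratio of scales.

**Lemma 4.2.** *Let $v$ be balanced and supported in $\Lambda_R$. There is a balanced $v^\sharp$, supported in $\Lambda_{4R}$ and with no terms of degree one, such that*
$$\|v^\sharp\|_2\lesssim R^{-d/2}\|v\|_{\rm ex},\qquad\|v^\sharp\|_p\lesssim\|v\|_p\quad(1\le p\le\infty).$$
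*Moreover, $v-v^\sharp=\sum_la_l(\tau_{z_l}-1)G_l$, where $\sum_l|a_l|\lesssim1$, $|z_l|\lesssim R$, and each $G_l$ is a conditional expectation of $v$ on a subset of $\Lambda_R$.*

**Lemma 4.3.** *There is $C$ with the following property. For every large $K$ there is $r_K$ such that, for $r\ge r_K$ and balanced $F$ supported in $\Lambda_r$,*
$$\|P_{K^2r^2}F\|_{\rm ex}\le CK^{-d/2-2}r^{d/2}\|F\|_2.$$

### 4.1. Proof of Proposition 4.1

Let $\theta(r,\sigma)$ be the supremum of $\|P_\sigma F\|_{\rm ex}/(r^{d/2}\|F\|_2)$ over balanced $F$ supported in $\Lambda_r$. It is bounded. For fixed $\sigma_*$, define the finite number
$$\Theta=\sup\{\theta(r,\sigma)(\sqrt\sigma/r)^a:\ r\ge r_K,\ \sigma\le\sigma_*\}.$$

Suppose $\sigma\ge2K^2r^2$ and $\|F\|_2=r^{-d/2}$. Put $R_k=2^k\lceil rK\log^2K\rceil$ and $v_k=P^{R_k}_{K^2r^2}F$. Each $v_k$ is balanced. By Lemma 3.2,
$$\|v_k-v_{k-1}\|_2\lesssim e^{-c2^k\log^2K}r^{-d/2}.$$
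By Lemma 4.3, (3.3) and Lemma 4.2, we have $R_0^{d/2}\|v_0^\sharp\|_2\lesssim K^{-d/2-2}$.

Up to an element of seminorm zero, $P_{K^2r^2}F=v_0^\sharp+\sum_{k\ge1}(v_k-v_{k-1})$. Apply $P_{\sigma-K^2r^2}$ to each term. This gives
$$\theta(r,\sigma)\le C\,\Theta\,K^{-d/2-2}(K\log^2K)^a(r/\sqrt\sigma)^a\le\tfrac12\Theta(r/\sqrt\sigma)^a$$
for a large fixed $K$.

The range $\sigma<2K^2r^2$ contributes at most $CK^a$ to $\Theta$. Thus $\Theta\lesssim K^a$, uniformly in $\sigma_*$. If $r<r_K$, regard $F$ as supported in $\Lambda_{r_K}$. ∎

### 4.2. Decomposition of the Current

**Corollary 4.4.** *For each $i$ and each large $R$,*
$$J_i=-\mathscr Lw_i+B_i+v_i^\sharp+\Gamma_i,$$
*where all terms are supported in $\Lambda=\Lambda_{CR}$ and have the following properties.*

- *$w_i$ is balanced, $\|w_i\|_\infty\lesssim R^2$ and $\|w_i\|_2\lesssim R^{2-d/2}$.*
- *$B_i$ is balanced, $\|B_i\|_\infty\lesssim R^{d+1}$ and $\mathbf E^\nu[B_i^2\mid N_\Lambda]\lesssim R^{-100}$.*
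- *$v_i^\sharp$ is balanced, $\|v_i^\sharp\|_\infty\lesssim1$ and $\|v_i^\sharp\|_2\lesssim R^{-d-1.99}$.*
- *$\Gamma_i=\sum_la_l(\tau_{z_l}-1)G_l$ with $\sum|a_l|\lesssim1$ and $|z_l|\lesssim R$. Each $G_l$ is either $J_i$ or a function with $\mathbf E^\nu G_l=0$, $\|G_l\|_\infty\lesssim1$ and $\|G_l\|_2\lesssim R^{-d/2}$.*
- *The degree-one part $\sum_yp_i(y)\bar\eta_y$ of $\Gamma_i$ satisfies $\sum_yp_i(y)=0$ and $\sum_yy_kp_i(y)=-D_{ik}+O(R^{-1})$.*

*Proof.* Let $F$ be the average of $\tau_xJ_i$ over $x\in\Lambda_{R/4}$, so that $\|F\|_2\lesssim R^{-d/2}$. With $\sigma=R^{1.998}$, define
$$w_i=\int_0^\sigma P_u^RF\,du,\qquad v_i=P_\sigma^RF,\qquad B_i=(\mathscr L-\mathscr L^R)w_i,\qquad\Gamma_i=(J_i-F)+(v_i-v_i^\sharp).$$
The identity follows from $\mathscr L^Rw_i=v_i-F$.

The conditional bound on $B_i$ follows from Lemma 3.2. Here we use that the lemma is uniform in the density, and that each canonical measure is at most $|\Lambda|+1$ times a Bernoulli measure.

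Since $\|P_\sigma F\|_{\rm ex}=\|P_\sigma J_i\|_{\rm ex}$, Proposition 4.1 and (3.3) give $\|v_i\|_{\rm ex}\lesssim R^{-d/2-1.99}$. Lemma 4.2 and contractivity give the remaining norm bounds.

For the last item, $\sum_yp_i(y)=0$ because $\Gamma_i$ is balanced. Translating a balanced function does not change the first moment of its degree-one coefficients. So Lemma 3.2 gives
$$\chi\sum_yy_kp_i(y)=\sum_yy_k\mathrm{Cov}_\nu(P_\sigma J_i,\eta_y)+O(R^{-1}).$$
At $\sigma=0$ the sum on the right equals $-\chi\hat c_i(\rho)\delta_{ik}$. By reversibility and the continuity equation, its derivative is $\sum_x\mathrm{Cov}_\nu(P_\sigma J_i,\tau_xJ_k)$. This derivative is $O(\sigma^{-2})$ by Proposition 4.1. Now compare with (1.1). ∎

### 4.3. Proofs of Technical Estimates

*Proof of Lemma 4.2.* Let $n=2R+1$. For $\epsilon\in\{0,1\}^d$, let $\Lambda(\epsilon)=\prod_i[-R,R+\epsilon_in]$. Define
$$S_\epsilon=\sum_x\mathbf E^\nu[\tau_xv\mid\mathscr F_{\Lambda(\epsilon)}],\qquad v^\sharp=n^{-d}\sum_\epsilon(-1)^{d-|\epsilon|}S_\epsilon.$$
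At most $(3n)^d$ terms of $S_\epsilon$ are nonzero, which gives the $L^p$ bound.

For $A\subset\Lambda(\epsilon)$, the coefficient of $\bar\eta_A$ in $S_\epsilon$ is $\sum_xv_{A+x}$. It vanishes when $|A|=1$. Also $\|v\|_{\rm ex}^2$ is the sum of $\chi^{|A|}(\sum_xv_{A+x})^2$ over translation classes of sets $A$. Hence $\|S_\epsilon\|_2^2\le|\Lambda(\epsilon)|\,\|v\|_{\rm ex}^2$, which gives the $L^2$ bound.

Each term of $S_\epsilon$ equals $\tau_x\mathbf E^\nu[v\mid\mathscr F_I]$ with $I=(\Lambda(\epsilon)-x)\cap\Lambda_R$. Consider one coordinate. As $x_i$ varies, every nonempty proper initial or final segment of $[-R,R]$ occurs once, and the whole interval occurs $1+\epsilon_in$ times. In the alternating sum, $I=\Lambda_R$ therefore has signed multiplicity $n^d$, and every other nonempty $I$ has signed multiplicity zero. Thus
$$v^\sharp-v=n^{-d}\sum_\epsilon(-1)^{d-|\epsilon|}\sum_x(\tau_x-1)\,\mathbf E^\nu[v\mid\mathscr F_{\Lambda(\epsilon)-x}].$$
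This is the required representation, and it shows that $v^\sharp$ is balanced. ∎

*Proof of Lemma 4.3.* Fix $K$, let $\sigma=K^2r^2$, and take a sequence $F=F^{(r)}$ with $\|F\|_2=1$ and $r\to\infty$. It suffices to show that $\limsup r^{-d/2}\|P_\sigma F\|_{\rm ex}\le CK^{-d/2-2}$.

Let $g$ be supported in $\Lambda_r$ with $\|g\|_2\le1$. Lemma 3.2 and (3.3) give, for every large $A$,
$$r^{-d/2}\|P_\sigma g\|_{\rm ex}\le C_K\big(A^{d/2}\|P_\sigma g\|_2+e^{-cA}\big).$$
We may therefore discard parts $g$ of $F$ for which $\|P_\sigma g\|_2$ is arbitrarily small.

*Step 1: removing small scales.* Partition $\Lambda_r$ into $m^d$ equal cubes. We may enlarge it by $O(m)$ for this purpose. Let $F_1$ be the conditional expectation of $F$ given the particle numbers in these cubes. By (C1) and the spectral theorem,
$$|\langle F-F_1,P_\sigma G\rangle|\lesssim\frac rm\Big(\sum_b\|\nabla_bP_\sigma G\|_2^2\Big)^{1/2}\lesssim\frac{\|G\|_2}m.$$
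So $F-F_1$ can be discarded for large $m$.

*Step 2: removing high degrees.* Let $F_2$ be the part of $F_1$ of degree at most $n_0$, and let $g=F_1-F_2$. Comparison of Dirichlet forms gives
$$\|P_\sigma g\|_2^2\le\langle g,(1-2\sigma\mathscr L)^{-1}g\rangle\le\langle g,(1-c\sigma\mathscr L_0)^{-1}g\rangle=\int_0^\infty e^{-u}\langle g,e^{cu\sigma\mathscr L_0}g\rangle\,du.$$
By (C3) and Schur's test, the last inner product is at most $\max_x\mathbf P_x(X_{cu\sigma}\in\Lambda_{2r})^{n_0}$. For each $u>0$, the maximum stays bounded away from $1$ as $r\to\infty$. So $g$ can be discarded for large $n_0$.

*Step 3: the Gaussian limit.* The function $F_2$ is balanced and has the form
$$F_2=\sum_{n=1}^{n_0}r^{-nd/2}\sum_{x_1,\dots,x_n\text{ distinct}}k_n^{(r)}(x_1/r,\dots,x_n/r)\,\bar\eta_{x_1}\cdots\bar\eta_{x_n}.$$
The kernels are symmetric and constant on products of the cubes. Along a subsequence they converge to kernels $k_n$ supported in $[-1,1]^{dn}$, with
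$$\int k_n=0,\qquad\sum_nn!\chi^n\|k_n\|_{L^2}^2\le1.$$
By the law of large numbers for diagonal sums, $F_2$ differs by $o(1)$ in $L^2$ from the corresponding Wick polynomial in the normalized particle numbers.

Apply (C2) on $\Lambda_{Ar}$, and then let $A\to\infty$ using Lemma 3.2. Indicators of cubes are allowed as test functions by $L^2$ approximation. Moments converge by stationarity and Hoeffding's inequality. For $x\in\mathbb R^d$ we obtain
$$\mathrm{Cov}_\nu(F_2,\tau_{\lfloor rx\rfloor}P_{2\sigma}F_2)\to\sum_nn!\chi^n\big\langle k_n,(\tau_xe^{2K^2\mathscr A})^{\otimes n}k_n\big\rangle.$$
Lemma 3.2 bounds the left side by $Ce^{-c|x|/K}$. Integrating in $x$ gives
$$r^{-d}\|P_\sigma F_2\|_{\rm ex}^2\to\sum_n\frac{n!\chi^n}{(2\pi)^{d(n-1)}}\int_{\xi_1+\dots+\xi_n=0}|\mathcal Fk_n(\xi)|^2e^{-2K^2\sum_l\xi_l\cdot D\xi_l}\,d\xi_1\cdots d\xi_{n-1},$$
where $\mathcal F$ is the Fourier transform.

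We have $\mathcal Fk_n(0)=0$. By symmetry, the linear term of $\mathcal Fk_n$ depends only on $\xi_1+\dots+\xi_n$, so it vanishes on the domain of integration. Hence $|\mathcal Fk_n(\xi)|\le C^n|\xi|^2\|k_n\|_{L^2}$ there. The term $n=1$ is zero. For large $K$ the sum is at most
$$\sup_{n\ge2}C^nK^{-d(n-1)-4}\lesssim K^{-d-4},$$
with a constant independent of $m$ and $n_0$. ∎

## 5. Key Estimates for the Entropy

**Proposition 5.1.** *Property $\mathbf H(d/2)$ holds.*

We use three ingredients. The first gives a starting exponent, the second controls early times, and the third linearizes the evolution.

**Lemma 5.2.** *Property $\mathbf H(\alpha_0)$ holds for some $\alpha_0>0$.*

**Lemma 5.3.** *Assume $\mathbf H(\alpha)$. If $\phi$ is a test function at scale $L$ and $L\le s\le L^2\le T$, then*
$$Y_s(\phi)-Y_0(\phi)\prec L^{-\alpha}(s/L^2)^{0.01}.$$

**Lemma 5.4.** *Assume $\mathbf H(\alpha)$ with $\alpha\ge\alpha_0$. For each small $\delta>0$ there is $\kappa>0$, independent of $\alpha$, such that the following holds. Let $\ell\le\sqrt t$, $t\le T$ and $\Xi=\sqrt t/\ell$. Then*
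$$Y_t(\varphi_\ell)=Y_0(e^{t\mathscr A}\varphi_\ell)+\mathfrak M+\mathrm{Err},\qquad\mathrm{Err}\prec\Xi^Ct^{-\alpha/2-\kappa},\qquad|\mathrm{Err}|\lesssim t^C.$$
*Here $\mathfrak M$ is the increment over $[t^{1-\delta/2},t]$ of the Dynkin martingale of a function $Z_s$, which depends on $\mu$ only through $\rho$. The jump $\nabla_bZ_s$ is supported within distance $Ct^\delta$ of $b$, and*
$$|\nabla_bZ_s|\lesssim\Xi^Ct^{C\delta}t^{-(d+1)/2}(1+|b|/\sqrt t)^{-d-1}.\tag{5.1}$$
*The exponent $C$ depends only on $d$. The same holds for translates of $\varphi_\ell$.*

### 5.1. Proof of Proposition 5.1

Assume $\mathbf H(\alpha)$. By (2.1), (2.3) and (5.1), we have $\mathfrak M\prec\Xi^Ct^{-d/4+C\delta}$. Set $\alpha'=\min(\alpha+2\kappa,\,d/2-2C\delta)$. Lemmas 3.4 and 5.4 give $u_\ell(x)\prec\Xi^Ct^{-\alpha'/2}$ at time $t$.

Fix a small $\theta>0$. Integrate (3.2) over $[t/2,t]$ with $r=\lfloor t^{1/2-\theta}\rfloor$ and $W\ge\sqrt t$. We obtain
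$$\mathfrak e(t)\lessapprox e^{-ct^{2\theta}}+t^{-\alpha'+C\theta}.$$
Since $\theta$ is arbitrary and $t\le T$, this is $\mathbf H(\alpha')$.

Starting from Lemma 5.2, finitely many such steps give $\mathbf H(d/2-2C\delta)$. Since $\delta$ is arbitrarily small, $\mathbf H(d/2)$ follows. ∎

### 5.2. Proof of Lemma 5.2

Let $Z=W^{-d}\sum_x\zeta(x)u_r(x)^2$ with $r\le W$. Then
$$|\nabla_bZ|\lesssim W^{-d}\zeta(b)\,r^{-d-1}\Big(1+\sum_{|x-b|\le r}|u_r(x)|\Big).$$
The function $\nabla_bZ$ changes sign under the exchange on $b$. So for any $\Lambda$ containing its support and $S_b$,
$$|\mathbf E^qc_b\nabla_bZ|\lesssim\|\nabla_b\sqrt{f_\Lambda}\|_2\,\big(\mathbf E^q(\nabla_bZ)^2\big)^{1/2}.$$
Sum over $b$, and use (2.2) and convexity of the Dirichlet form. This gives
$$V_r'\lesssim r^{-1}(V_r+r^{-d})^{1/2}(\mathfrak d+W^{-d}j)^{1/2}+W^{-d}j.$$
Let $\beta=T^\varepsilon$. Lemma 3.4 gives $V_r(0)\lesssim\beta r^{-d}$. Hence, for $s\le r^2$,
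$$V_r(s)\lesssim\beta r^{-d}+r^{-2}\Big(\int_0^s\mathfrak d^{1/2}\Big)^2.\tag{5.2}$$

Let $K$ be large, let $S=\min(T,W^2/K^4)$, and set $m=\sup_{s\le S}(1+s)^\alpha\mathfrak e(s)$. The exponent $\alpha\le1/4$ is chosen below. Integrating (3.1) over dyadic intervals gives
$$\Big(\int_0^s\mathfrak d^{1/2}\Big)^2\lesssim(m+\beta)s^{1-\alpha}\qquad(1\le s\le S).$$
Take $r=\lceil K\sqrt s\rceil$ in (3.2) and (5.2). With constants independent of $K$,
$$\mathfrak e'\le-\frac c{K^2s}\mathfrak e+\frac C{K^2s}(K^{-2}m+\beta)s^{-\alpha}+CW^{-d}j.$$
Choose $2\alpha=c/K^2$, multiply by $s^{2\alpha}$ and integrate from $1$. We get $m\le C(K^{-2}m+\beta)$. So $m\lesssim\beta$ for a large fixed $K$.

This proves the claim for $W\ge K^2\sqrt s$. The remaining values of $W$ follow by monotonicity of entropy in the domain. ∎

### 5.3. Proof of Lemma 5.3

We first record some consequences of $\mathbf H(\alpha)$. Let $1\le s\le s'\le T$ and $h=s^{-\alpha}$. Let $L\ge\sqrt{s'}$ and $R\lesssim L$, and suppose $|\psi(x)|\lesssim L^{-d}(1+|x-x_0|/L)^{-d-1}$. Integrate (3.1) with $W$ of order $L$. Superadditivity of entropy and convexity of the Dirichlet form give
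$$\sup_{s\le u\le s'}\sum_x|\psi(x)|\,\mathfrak H_{x+\Lambda_R}(\mathbf Q_u)+\int_s^{s'}\sum_x|\psi(x)|\,\mathfrak D_{x+\Lambda_R}(\mathbf Q_u)\,du\lessapprox R^dh.\tag{5.3}$$
Apply Lemma 3.3 to the functions in Corollary 4.4. We obtain
$$\int_s^{s'}\big|\mathbf E^{\mathbf Q_u}(v_i^\sharp+B_i)[\psi]\big|\,du\lessapprox\sqrt{s'h}\,\big(R^{-d/2-0.99}+R^{d+1}\sqrt h\big)+R^{2d+3}h,\tag{5.4}$$
$$|\mathbf E^{\mathbf Q_u}G_l[\psi]|+R^{-2}|\mathbf E^{\mathbf Q_u}w_i[\psi]|\lessapprox\sqrt h\,(1+R^d\sqrt h),\tag{5.5}$$
$$\sum_b\mathbf E^{\mathbf Q_u}(\nabla_bw_i[\psi])^2\lessapprox L^{-d}R^{d+4}(1+R^{2d}h).\tag{5.6}$$
For (5.6), note that only $O(R^d)$ translates of $w_i$ meet a given bond. Use Cauchy–Schwarz over these translates and then (3.4).

*Step 1: one dyadic interval.* Suppose $s'\le2s$ and $\sqrt{s'}\le L\le s$, and let $\psi$ be a test function at scale $L$. Let $I_i(\psi)$ be the sum over $x$ of $\psi(x)$ times the net number of particles crossing from $x$ to $x+e_i$ during $[s,s']$. With $\lambda=L/\sqrt s$, we claim that
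$$I_i(\psi)\prec\sqrt{sh}\;\lambda^{0.98-\alpha}.\tag{5.7}$$

Use Corollary 4.4 with $R$ of order $\lambda^{0.21}$. Then $I_i(\psi)$ is the sum of four kinds of terms:

- the time integral of $(v_i^\sharp+B_i)[\psi]$, which is bounded by (5.4);
- the time integral of $\Gamma_i[\psi]$, which gains a factor $R/L$ by summation by parts and is then bounded by (5.5);
- the values of $w_i[\psi]$ at times $s$ and $s'$, which are bounded by (5.5);
- the martingales of $I_i(\psi)$ and $w_i[\psi]$, which are bounded by (2.3) and (5.6).

Since $L^{-d/2}\le\lambda^{-d/2}\sqrt h$, we find
$$\frac{|\mathbf E^{\mathbf Q}I_i(\psi)|}{\sqrt{sh}}\lessapprox R^{-d/2-0.99}+R^{d+1}\sqrt h+R^{2d+3}\sqrt{h/s}+(1+R^d\sqrt h)\Big(\frac R\lambda+\frac{R^2}{\sqrt s}+\frac{R^{d/2+2}}{\lambda^{d/2}}\Big).$$
We have $\sqrt s\ge\lambda$ and $\sqrt h\le\lambda^{-\alpha}$. For $d\le3$:

- The first term is $O(\lambda^{0.98-d/2})$, because $2.49\times0.21>0.52$.
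- The second term is $O(\lambda^{0.84-\alpha})$, and the third is $O(\lambda^{0.89-\alpha})$.
- The factor $1+R^d\sqrt h$ is $O(\lambda^{d/2-\alpha})$.
- The last bracket is $O(\lambda^{-0.58}+\lambda^{0.74-d/2})=O(\lambda^{0.98-d/2})$.

Since $\alpha\le d/2$, the claim (5.7) follows from (2.1).

*Step 2: summing over times.* Now let $\phi$ and $L$ be as in the lemma. We have $Y_{s'}(\phi)-Y_s(\phi)=\sum_iI_i(\nabla_i\phi)$. On a dyadic interval with $s\ge L$, (5.7) bounds this by $L^{-\alpha}(s/L^2)^{0.01}$.

If $s<L$, use a smooth partition of unity at scale $s$. Up to a negligible tail, $L\nabla_i\phi$ is a sum of $O((LT^\varepsilon/s)^d)$ compactly supported pieces. Each piece is $(s/L)^d$ times a test function at scale $s$. Apply (5.7) to each piece and then use Lemma 3.4. The mean is negligible by the same lemma. This gives
$$Y_{s'}(\phi)-Y_s(\phi)\prec L^{-1}(s/L)^{d/2}s^{0.99-\alpha}\le L^{-\alpha-0.01}.$$
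On a bounded initial interval, the number of exchanges on each bond is $\prec1$, and the same argument gives $L^{-1-d/2}$. Summing over $O(\log T)$ intervals completes the proof. ∎

### 5.4. Proof of Lemma 5.4

We may assume that $t$ is large. Set $t_1=t^{1-\delta/2}$, $h=t_1^{-\alpha}$, $R=\lceil t^\delta\rceil$ and $\phi_s=e^{(t-s)\mathscr A}\varphi_\ell$. Up to a factor $\Xi^C$, the function $\phi_s$ and its first four derivatives obey the bounds for test functions at scale $\sqrt t$. Define
$$Z_s=Y(\phi_s)+\sum_iw_i[\nabla_i\phi_s].$$
Then (5.1) holds. By Corollary 4.4,
$$(\partial_s+\mathscr L)Z_s=\sum_i(v_i^\sharp+B_i)[\nabla_i\phi_s]-\sum_iw_i[\nabla_i\mathscr A\phi_s]+\Big(\sum_i\Gamma_i[\nabla_i\phi_s]-Y(\mathscr A\phi_s)\Big).$$
We bound the $\mathbf Q$-expectation of each part, integrated over $[t_1,t]$. All bounds below hold in the sense of $\lessapprox$, and we omit a common factor $\Xi^C\sqrt h$.

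- By (5.4), the first sum contributes $R^{-1}+R^C\sqrt h$.
- By (5.5), the second sum contributes $R^Ct^{-1/2}$. So do the values of $Z_s-Y(\phi_s)$ at $s=t_1$ and $s=t$.
- Take the degree-one part of $\Gamma_i$ and expand $\phi_s$ by Taylor's formula. By Corollary 4.4, the result equals $Y(\mathscr A\phi_s)$ up to a weight of relative size $R^{-1}+R^Ct^{-1/2}$. By (3.4) and (5.3), the difference contributes $R^{-1}+R^Ct^{-1/2}$.

It remains to treat the terms of degree at least two in $\Gamma_i$. Let $G$ be $G_l$ minus its degree-one part, so that $\|G\|_\infty\lesssim1$. Take $m\gg R$ and put $\bar G=\mathbf E^\nu[G\mid N_{\Lambda_m}]$. This conditional expectation averages the coefficients of each degree. By Cauchy–Schwarz, it multiplies the squared norm of the degree-$n$ part by at most $(CR/m)^{dn}$. Hence $\|\bar G\|_2\lesssim(R/m)^d$.

Sum by parts. Apply (3.4) to $\bar G$, apply (3.5) to the balanced function $G-\bar G$, and use (5.3) on blocks of size $m$. The contribution is at most
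$$R^C\big(m^{-1/2}+m^C\sqrt h+m^Ct^{-1/2}\big).$$

Choose $m=R^{2C+2}$, and take $\delta$ small in terms of $\alpha_0$. Every contribution is then $O(R^{-1})$. Since $R^{-1}\sqrt h\le t^{-\alpha/2-\delta/2}$, (2.1) gives
$$Y_t(\varphi_\ell)-Y_{t_1}(\phi_{t_1})-\mathfrak M\prec\Xi^Ct^{-\alpha/2-\delta/2}.$$
Finally, Lemmas 5.3 and 3.4 give
$$Y_{t_1}(\phi_{t_1})-Y_0(\phi_{t_1})\prec t^{-\alpha/2-\delta/200},\qquad Y_0(\phi_{t_1}-\phi_0)\prec t^{-d/4-\delta/2}.$$
This proves the estimate with $\kappa=\delta/200$. The deterministic bound on $\mathrm{Err}$ is immediate from the formulas. ∎

## 6. Proof of Theorem 1.2

From now on $T=t$. We translate the initial configuration by a uniform element of the period cell. The process is then translation invariant with density $\rho$, and the left side of Theorem 1.2 is $\mathbf Ef(\eta(t))$.

For $n\ge2$, define the smeared monomial
$$U_{n,r}=\frac{\sum\varphi_r(x_1)\cdots\varphi_r(x_n)\,\bar\eta_{x_1}\cdots\bar\eta_{x_n}}{\sum\varphi_r(x_1)\cdots\varphi_r(x_n)},$$
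where both sums run over distinct sites. We have $|U_{n,r}|\le1$ and $\hat U_{n,r}(\rho')=(\rho'-\rho)^n$. The moment inequality for multilinear forms in bounded independent variables gives $\|U_{n,r}\|_p\lesssim p^{n/2}r^{-nd/2}$.

Fix a small $\theta>0$ and set $\ell=t^{1/2-\theta}$. The three ingredients are as follows.

**Lemma 6.1.** *If $\theta$ is small enough, there is $\kappa>0$ such that*
$$\mathbf EU_{2,\ell}(\eta(t))=\frac{\chi_0-\chi}{(8\pi t)^{d/2}\sqrt{\det D}}+O(t^{-d/2-\kappa}),$$
*and $\mathbf EU_{n,\ell}(\eta(t))=O(t^{-d/2-\kappa})$ for each $n\ge3$.*

**Lemma 6.2.** *Let $F$ be balanced and supported in $\Lambda_r$ with $r\le\ell$. Suppose $\|F\|_\infty\lesssim1$ and $\|F\|_p\lesssim p^Cr^{-d}$ for all $p\ge2$. Then*
$$t^{-1}\int_{t/2}^t|\mathbf EF(\eta(s))|\,ds\lessapprox t^{-d/2}(r/\sqrt t)^{0.02}.$$

**Lemma 6.3.** *If $F$ is supported in $\Lambda_\ell$ and $\|F\|_\infty\lesssim1$, then $|\partial_s^k\mathbf EF(\eta(s))|\lessapprox t^{-k}$ for $s\in[t/2,t]$ and each fixed $k$.*

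*Proof of Theorem 1.2.* Write $f=\hat f(\rho)+\sum_{A\ne\emptyset}f_A\bar\eta_A$. Terms of degree one have mean zero, and $\sum_{|A|=2}f_A=\hat f''(\rho)/2$. By Lemma 6.1, it suffices to fix $A$ with $n=|A|\ge2$ and to bound
$$m(s)=\mathbf E(\bar\eta_A-U_{n,\ell})(\eta(s))$$
at $s=t$.

Write $\bar\eta_A-U_{n,\ell}$ as a telescoping sum over the dyadic scales $r=2^{-k}\ell$. It consists of the terms $U_{n,r/2}-U_{n,r}$ and one term of bounded range. Each term satisfies the hypotheses of Lemma 6.2. Therefore
$$\bar m:=t^{-1}\int_{t/2}^t|m(s)|\,ds\lessapprox t^{-d/2-0.02\theta}.$$
The Gagliardo–Nirenberg inequality on $[t/2,t]$ gives
$$|m(t)|\le C_k\Big(\bar m+\bar m^{k/(k+1)}\big(t^k\sup|m^{(k)}|\big)^{1/(k+1)}\Big).$$
By Lemma 6.3 with $k$ large, $|m(t)|\lesssim t^{-d/2-0.01\theta}$. ∎

### 6.1. Proofs of Technical Estimates

We begin with three consequences of Proposition 5.1. Throughout, $s\in[t/4,t]$ and $\varepsilon>0$ is fixed.

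First, if $\mathscr E\in\mathscr F_{\Lambda_{C\sqrt t}}$, then
$$\nu(\mathscr E)\le e^{-t^\varepsilon}\quad\Longrightarrow\quad\mathbf P(\eta(s)\in\mathscr E)\lesssim t^{-M}.\tag{6.1}$$
Otherwise, for some shift of $\mu$, conditioning on $\{\eta(s)\in\mathscr E\}$ gives an admissible law with local entropy at least $t^\varepsilon$. This contradicts $\mathbf H(d/2)$. In particular, suppose $g$ is supported in this cube and $\|g\|_p\lesssim p^Cb$ for all $p\geq2$. Then $g(\eta(s))\prec b$.

Second, let $F$ be polynomially bounded and supported in $\Lambda_{R/2}$. Suppose $t^\varepsilon\sqrt\sigma\le R\lesssim\sqrt t$ and $s\ge t/2$. Then
$$\mathbf EF(\eta(s))=\mathbf E\,P_\sigma^RF(\eta(s-\sigma))+O(t^{-M}).\tag{6.2}$$
Indeed, the difference equals $\int_0^\sigma\mathbf E\,(\mathscr L-\mathscr L^R)P_u^RF(\eta(s-u))\,du$. Lemma 3.2, Chebyshev's inequality and (6.1) show that it is negligible.

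Third, translation invariance, convexity and (5.3) give, for $R\lesssim\sqrt t$,
$$\sup_{t/4\le s\le t}\mathfrak H_{\Lambda_R}(\mathbf P_s)+\int_{t/4}^t\mathfrak D_{\Lambda_R}(\mathbf P_s)\,ds\lessapprox R^dt^{-d/2}.\tag{6.3}$$

*Proof of Lemma 6.1.* For $n\ge3$, (6.1) gives $U_{n,\ell}(\eta(t))\prec\ell^{-3d/2}$. This suffices for small $\theta$.

For $n=2$, apply Lemma 5.4 with $\alpha=d/2$ to each shift of $\mu$, and also to the stationary process. The same function $Z_s$ appears in all cases, and
$$\mathbf E\mathfrak M^2=\int_{t_1}^t\sum_b\mathbf E\,c_b(\nabla_bZ_s)^2\,ds.$$
By (5.1), (5.3) and Pinsker's inequality, this differs from its stationary value by $O(\Xi^Ct^{-d/2-1/8+C\delta})$. We take $\delta$ small.

In the stationary case $\mathbf EY_t(\varphi_\ell)^2=\chi\sum_x\varphi_\ell(x)^2$ exactly. Lemma 5.4 then gives $\mathbf E\mathfrak M^2\lesssim\Xi^Ct^{-d/2}$, so the same bound holds for our process.

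The martingale increment is orthogonal to $Y_0(\phi)$, where $\phi=e^{t\mathscr A}\varphi_\ell$. By Assumption 1.1 and Lemma 3.4,
$$\mathbf EY_0(\phi)^2=\chi_0\sum_x\phi(x)^2+O(t^{-(d+1)/2}).$$
Square the decomposition in Lemma 5.4 and subtract its stationary version. For some $\kappa'>0$ independent of $\theta$,
$$\mathbf EY_t(\varphi_\ell)^2-\chi\sum_x\varphi_\ell(x)^2=(\chi_0-\chi)\sum_x\phi(x)^2+O(t^{-d/2-\kappa'+C\theta}).$$
Since $\mathbf E\bar\eta_x(t)^2=\chi$, the left side equals $(1-\sum_x\varphi_\ell(x)^2)\,\mathbf EU_{2,\ell}(\eta(t))$. Also
$$\sum_x\phi(x)^2=(8\pi t)^{-d/2}(\det D)^{-1/2}\,(1+O(t^{-\theta})).$$
Choosing $\theta<\kappa'/(2C)$ finishes the proof. ∎

*Proof of Lemma 6.2.* Set $\lambda=\sqrt t/r$, $K=\lambda^{0.21}$, $\sigma=K^2r^2$ and $R=\lceil Krt^\varepsilon\rceil$, with $\varepsilon$ small. Let $v=P^R_\sigma F$. By (6.2), Lemma 4.2 and translation invariance,
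$$\mathbf EF(\eta(s))=\mathbf Ev^\sharp(\eta(s-\sigma))+O(t^{-M}).$$
Proposition 4.1, (3.3) and Lemma 4.2 give
$$\|v^\sharp\|_2\lesssim K^{-d/2-1.99}(Rr)^{-d/2},\qquad\|v^\sharp\|_p\lesssim p^Cr^{-d}.$$

Let $g$ be $v^\sharp\mathbf 1\{|v^\sharp|\le t^\varepsilon r^{-d}\}$ minus its conditional expectation given $N_{\Lambda_{4R}}$. Then $g$ is balanced, $\|g\|_2\le\|v^\sharp\|_2$ and $\|g\|_\infty\le2t^\varepsilon r^{-d}$. The difference $v^\sharp-g$ is bounded and has $L^2$ norm $O(e^{-t^{\varepsilon'}})$ for some $\varepsilon'>0$. It is negligible by (6.1).

Apply (3.5) to $g$, average over $s$, and use (6.3). The time average in the lemma is at most
$$Ct^{-d/2+C\varepsilon}\Big(K^{-d/2-0.99}\lambda^{d/2-1}+K^{d+1}\lambda^{-1}+K^{d+2}\lambda^{-2}\Big).$$
For $d\le3$ the bracket is $O(\lambda^{-0.02})$. Since $\varepsilon$ is arbitrary, the lemma follows. ∎

*Proof of Lemma 6.3.* The derivative equals $\mathbf E\mathscr L^kF(\eta(s))$. Take $R=\lceil\sqrt t\rceil$ and $\sigma=t^{1-2\varepsilon}$. For large $t$ we have $\mathscr L^kF=(\mathscr L^R)^kF$. By (6.2), the derivative equals
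$$\mathbf E\,(\mathscr L^R)^kP^R_\sigma F(\eta(s-\sigma))+O(t^{-M}).$$
By (C4), $\|(\mathscr L^R)^kP^R_\sigma F\|_p\lesssim(p/\sigma)^k$ for all $p\ge2$. This function is polynomially bounded, so (6.1) shows that its expectation is $\lessapprox\sigma^{-k}$. Since $\varepsilon$ is arbitrary, the lemma follows. ∎
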